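# Maximal rank for general matrices of forms: Fröberg's conjecture and the cohomology of kernel bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fröberg's conjecture for $s\ge 2^n$ general complex forms of the same degree in $n+1$ variables. For any number of general forms of degrees at least $e\ge2$, in any number of variables, we prove the conjecture up to degree $2e-3\log_2e$. Both results extend to matrices of forms, and both follow from a bound on the dimension of catalecticant rank loci. By a separate argument on an elliptic curve, we prove the conjecture of Coskun, Huizenga and Smith that the general Steiner bundle on $\mathbb P^n$ has natural cohomology.

## 1. Introduction

Let $S=\mathbb C[x_0,\dots,x_n]$ with $n\ge1$, and put $N_j=\dim S_j=\binom{n+j}{n}$. When does a general map

$$M:\ \bigoplus_{i=1}^s\mathcal O_{\mathbb P^n}(a_i)\longrightarrow\bigoplus_{j=1}^b\mathcal O_{\mathbb P^n}(d_j)\tag{1}$$

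have maximal rank on global sections? This question governs the cohomology of the kernel bundles studied by Coskun, Huizenga and Smith [CHS].

For $b=1$ it is part of Fröberg's conjecture [Fr]. That conjecture predicts that if $I$ is generated by general forms of degrees $e_1,\dots,e_s$, then the Hilbert series of $S/I$ is

$$\frac{\prod_i(1-z^{e_i})}{(1-z)^{n+1}},$$

truncated before its first nonpositive coefficient. Put $e=\min e_i$. In degrees $d<2e$ there are no Koszul syzygies, and the conjecture says that $\bigoplus_i S_{d-e_i}\to S_d$ has maximal rank.

### Previous results

Fröberg's conjecture is known in at most three variables (Fröberg [Fr], Anick [An]) and for $s\le n+2$ (Stanley [St], Watanabe). For forms of a single degree $e$, the following is also known.

- Hochster and Laksov [HL] proved it in degree $e+1$.
- Nenashev [Ne] proved it in degree $e+a$ when $|s-N_{e+a}/N_a|\ge N_a$. Other criteria appear in [Au, MM, BC].
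- Boij, Dannetun and Lundqvist [BDL] recently proved it in degree $e+2$ for $e>2$, and up to degree $2e-1$ when $n$ is sufficiently large in terms of $e$. Their general criterion in degree $e+a$ requires $N_{e+a}\ge N_a^2$. For fixed $n$, this confines it to degrees $e+O(\sqrt e)$.

For matrices, [CHS, Theorem 1.1] gives maximal rank for (1) when $0\le a_i<d_j$ and $s+b$ is sufficiently large in terms of $n$ and the degrees.

A *Steiner bundle* is the dual of the kernel of a surjection $\mathcal O^{b+r}\to\mathcal O(1)^b$. A bundle has *natural cohomology* if each of its twists has at most one nonzero cohomology group. Conjecture 1.4 of [CHS] states that the general Steiner bundle has natural cohomology. It is established there for $n=2$, for $n\mid r$, and for sufficiently large multiples of a given pair $(b,r)$.

### New results

**Theorem A.** *Consider general forms in $S$ of degrees $e_1,\dots,e_s$, with $e=\min e_i\ge2$.*

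1. *If at least $2^n$ of the $e_i$ equal $e$, then Fröberg's conjecture holds in all degrees.*
2. *In every case, the conjecture holds in all degrees $d\le 2e-\min\{\frac{n+1}2,\ 3\log_2e\}$.*
3. *If $n+1\ge2e$, the conjecture holds in all degrees $d\le2e-1$.*

Thus, for forms of equal degree in a fixed number of variables, only finitely many values of $s$ remain. In four variables these are $s=6$ and $s=7$.

Call a pair of integers $(a,d)$ with $d>2a\ge0$ **good** if at least one of the following holds:

- **(i)** $N_d\ge2^nN_a$, which is the case whenever $d-2a\ge\frac{n+1}2$;
- **(ii)** $n\ge2a+1$;
- **(iii)** $d-2a\ge3\log_2(a+1)$.

**Theorem B.**

1. *Suppose all $a_i\ge0$ and $(\max a_i,\min d_j)$ is good. Then the general map (1) has maximal rank on global sections, for all $s$ and $b$.*
2. *If $e\ge1$ and $s\ge2^nb$, then every twist of the general map $\mathcal O^s\to\mathcal O(e)^b$ has maximal rank on global sections.*

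In part 1 the hypothesis of [CHS] that the ranks be large has disappeared. As a condition uniform in $n$, (iii) is optimal up to the logarithmic term, because maximal rank can fail at $d=2a$ [CHS, Example 1.3].

**Theorem C.** *For all $n\ge2$, $r\ge n$ and $b\ge1$, the kernel of the general map $\mathcal O_{\mathbb P^n}^{b+r}\to\mathcal O_{\mathbb P^n}(1)^b$ has natural cohomology, and so does its dual. That is, Conjecture 1.4 of [CHS] is true.*

Theorems A and B come from a dimension estimate. For $d=a+e$, a functional $\phi\in S_d^*$ defines the *catalecticant* bilinear form $(u,w)\mapsto\phi(uw)$ on $S_a\times S_e$. For subspaces $X\subset S_a$ and $Y\subset S_e$, put

$$\Sigma_\rho(X,Y)=\{\phi\in S_d^*:\ \operatorname{rank}\phi|_{X\times Y}\le\rho\}.$$

**Theorem D.** *Let $d>2a\geq 0$ and $e=d-a$. Then for all $\rho\ge0$,*

$$\dim\Sigma_\rho(S_a,S_e)\le\rho\,\max\{2^n,\ N_d/N_a\}.\tag{2}$$

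*If $(a,d)$ is good, then*

$$\dim\Sigma_\rho(S_a,S_e)\le\rho\,N_d/N_a.\tag{3}$$

We do not prove all of Fröberg's conjecture. With fewer than $2^n$ forms of least degree, our method does not address the Koszul syzygies in degrees $d\ge2e$. We also do not know whether (3) holds for every $d>2a$.

**Method.** The incidence arguments of [HL, CHS, BDL] stratify the possible syzygies. We instead stratify the functionals on the cokernel. The classical description of tangent spaces to catalecticant loci (see [IK]) then leads to lower bounds on products of subspaces of forms, which we prove in §3. Theorem D is proved in §§4–5, and Theorems A and B in §6.

Section 2 proves Theorem C and is independent of the rest. The bundles used there are linear restrictions of generalized Schwarzenberger bundles in the sense of Arrondo [Ar].

## 2. Steiner bundles

We use the following facts about a complex elliptic curve.

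- Semistable bundles of every rank and degree exist [At].
- A semistable bundle of degree zero is an iterated extension of line bundles of degree zero [At].
- Symmetric powers of semistable bundles are semistable [HuL, §3.2].
- A semistable bundle of negative slope has $H^0=0$. By Serre duality, one of positive slope has $H^1=0$.

**Proof of Theorem C.** We construct a $b\times(b+r)$ matrix $M$ of linear forms such that, for every $d\geq1$,

$$M_d:S_{d-1}^{\,b+r}\to S_d^{\,b}\quad\text{is injective if }rd\le nb\text{ and surjective if }rd\ge nb.\tag{4}$$

Suppose first that $r>n$. Let $C$ be an elliptic curve and $E$ a semistable bundle on $C$ of rank $n$ and degree $r$. Its slope exceeds $1$, so $H^1(E(-p))=0$ for every $p\in C$, and $E$ is globally generated. The locus where $n+1$ general sections fail to generate $E$ has codimension two, so it is empty. We obtain an exact sequence

$$0\to L\to S_1\otimes\mathcal O_C\to E\to0,$$

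where $L$ is a line bundle of degree $-r$. Write the first map as $\sum_k x_k\otimes\lambda_k$, with $\lambda_k:L\to\mathcal O_C$. Taking symmetric powers gives

$$0\to S_{d-1}\otimes L\to S_d\otimes\mathcal O_C\to\operatorname{Sym}^dE\to0.$$

Tensor with a line bundle $F$ of degree $-b$. Since $H^0(F)=0$, we get an exact sequence

$$0\to H^0(F\otimes\operatorname{Sym}^dE)\to S_{d-1}\otimes H^1(F\otimes L)\to S_d\otimes H^1(F)\to H^1(F\otimes\operatorname{Sym}^dE)\to0.$$

Here $h^1(F\otimes L)=b+r$ and $h^1(F)=b$. The middle map is $M_d$ for the matrix $M=\sum_k x_k\,H^1(1_F\otimes\lambda_k)$, which does not depend on $d$.

The bundle $F\otimes\operatorname{Sym}^dE$ is semistable of slope $rd/n-b$. This gives (4) whenever $rd\ne nb$. If $rd=nb$, the bundle is an iterated extension of line bundles of degree zero. For general $F$ none of these is trivial, so both cohomology groups vanish. This proves (4) for $r>n$.

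For $r=n$, make the same construction with $C=\mathbb P^1$, $E=\mathcal O(1)^n$ and $F=\mathcal O(-b-1)$. Then $F\otimes\operatorname{Sym}^dE$ is a sum of copies of $\mathcal O(d-b-1)$, and (4) follows again.

Injectivity in one degree implies injectivity in all lower degrees. Surjectivity in one degree implies surjectivity in all higher degrees. So (4) amounts to at most two open conditions, and it holds for the general matrix.

Let $K$ be the kernel bundle of the general matrix. The groups $H^0(K(j))$ and $H^1(K(j))$ are the kernel and cokernel of $S_j^{b+r}\to S_{j+1}^b$. Hence at most one of them is nonzero, and both vanish for $j\le-2$. Also $H^i(K(j))=0$ for $1<i<n$, and $H^n(K(j))=0$ for $j\ge-n$. So $K$ has natural cohomology, and by Serre duality so does $K^*$. ∎

## 3. Products of subspaces of forms

For a subspace $U\subset S_j$, write $c(U)$ for its codimension and put $\gamma(U)=c(U)/N_j$. The span of all products of elements of $U$ and $W$ is denoted $UW$.

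Encode a monomial $x_0^{m_0}\cdots x_n^{m_n}$ by the numbers $y_k=m_k+\dots+m_n$ for $1\le k\le n$. The monomials of degree $j$ become the distributive lattice

$$\Lambda_j=\{y\in\mathbb Z^n:\ j\ge y_1\ge\dots\ge y_n\ge0\},$$

ordered componentwise. Multiplication of monomials becomes addition. A set of monomials is *strongly stable* if it is closed under replacing a factor $x_k$ by $x_{k-1}$. This says exactly that it is a down-set in $\Lambda_j$.

In general coordinates, the initial monomials of a subspace in the reverse lexicographic order form a strongly stable set [Ei, §15.9]. Moreover $\operatorname{in}(UW)\supset\operatorname{in}(U)\operatorname{in}(W)$. In both lemmas below we may therefore assume that the subspaces are spanned by down-sets.

**Lemma 3.1.** *Let $U\subset S_a$ and $W\subset S_e$.*

1. *We have $\gamma(UW)\le\gamma(U)+\gamma(W)$. In particular $\gamma(US_e)\le\gamma(U)$.*
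2. *If $a\le e$ and $2\gamma(W)\le\frac{n+1}{a+n+1}\gamma(U)$, then $\gamma(UW)\le\gamma(U)$.*

*Proof.* Let $U$ and $W$ be spanned by down-sets $A$ and $B$. Put $\alpha=1-\gamma(U)$ and $\beta=1-\gamma(W)$.

Run a Pólya urn that starts with one ball of each colour $x_0,\dots,x_n$. At each step a random ball is drawn and returned together with a new ball of the same colour. Let $\xi_1,\xi_2,\dots$ be the colours drawn. A sequence of $j$ draws with product $\prod x_k^{m_k}$ has probability $n!\prod m_k!/(n+j)!$. So the draws are exchangeable, and the product of any $j$ of them is uniformly distributed on the monomials of degree $j$.

Put $u=\xi_1\cdots\xi_a$ and $w=\xi_{a+1}\cdots\xi_{a+e}$. If $uw\notin UW$, then $u\notin A$ or $w\notin B$. This proves part 1.

For part 2, use also the factorization $uw=u'w'$, where $w'=\xi_1\cdots\xi_e$ and $u'=\xi_{e+1}\cdots\xi_{e+a}$. By exchangeability and inclusion–exclusion,

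$$1-\gamma(UW)\ge2\Pr(u\in A,\ w\in B)-\Pr(u\in A,\ u'\in A).\tag{5}$$

After $a$ draws the urn contains $a+n+1$ balls. Every later draw descends from one of these and has its colour. The joint law of these ancestors does not depend on the colours, and each ancestor is uniformly distributed. Since $a\le e$, both $w$ and $u'$ consist of later draws.

Recolouring one factor of $u$ from $x_k$ to $x_{k-1}$, with the ancestors fixed, can only lower $w$. Hence $\Pr(w\in B\mid u)$ is a decreasing function on $\Lambda_a$. The FKG inequality [FKG] says that two decreasing functions on a finite distributive lattice are nonnegatively correlated under the uniform measure. Therefore

$$\Pr(u\in A,\ w\in B)\ge\alpha\beta.$$

Next consider the operator $(\mathcal Kf)(u)=\mathbb E[f(u')\mid u]$ on real functions on $\Lambda_a$. It is self-adjoint by exchangeability. Let $\|f\|$ be the largest change in $f$ caused by recolouring one factor of a monomial. This seminorm vanishes only on constants.

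Recolouring one factor of $u$ recolours on average $\lambda=a/(a+n+1)$ factors of $u'$. Hence $\|\mathcal Kf\|\le\lambda\|f\|$, and every eigenvalue of $\mathcal K$ on the orthogonal complement of the constants is at most $\lambda$. Applying this to $1_A-\alpha$ gives

$$\Pr(u\in A,\ u'\in A)\le\alpha^2+\lambda\alpha(1-\alpha).$$

Substituting both estimates in (5), we obtain

$$1-\gamma(UW)\ge\alpha+\alpha\big[(1-\lambda)\gamma(U)-2\gamma(W)\big]\ge\alpha.\qquad∎$$

**Lemma 3.2.** *Let $U\subset S_a$, $t\ge1$, and $\kappa=\max\{2^n,\ N_{2a+t}/N_a\}$. Then $c(U^2S_t)\le\kappa\,c(U)$.*

*Proof.* Let $U$ be spanned by a down-set $A$. For real $x\ge0$ put $P_r(x)=\prod_{k=1}^r\frac{x+k}k$, so that $N_j=P_n(j)$. Choose a real number $\theta\ge t$ with $P_n(2a+\theta)=\kappa N_a$.

*Step 1: for $1\le r\le n$, the function $g_r(x)=P_r(2x+\theta)/P_r(x)$ is nonincreasing on $[0,a]$.*

Write $g_r=q_1\cdots q_r$ with $q_k=1+\frac{x+\theta}{x+k}$, and put $h=\log(g_r/2^r)$. The numbers $q_k(a)$ decrease with $k$, and $q_1(a)\cdots q_n(a)=\kappa\ge2^n$. Hence $h(a)\ge0$. Differentiating,

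$$(x+\theta)(\log q_k)'=3-q_k-\frac2{q_k}\le1-\frac{q_k}2\le-\log\frac{q_k}2.$$

Summing over $k$ gives $(x+\theta)h'\le-h$. So $(x+\theta)h$ is nonincreasing, and $h\ge0$ on $[0,a]$. The same inequality now gives $h'\le0$ on $[0,a]$.

*Step 2: a coupling.*

Define Markov chains $2a=z_0\ge z_1\ge\dots\ge z_n\ge0$ and $a=u_0\ge u_1\ge\dots\ge u_n\ge0$ as follows. For integers $0\le j\le i$ and $r=n-k+1$, set

$$\Pr(z_k\le j\mid z_{k-1}=i)=\frac{P_r(j+\theta)}{P_r(i+\theta)},\qquad \Pr(u_k\le j\mid u_{k-1}=i)=\frac{P_r(j)}{P_r(i)}.$$

Since $P_r(x)-P_r(x-1)=P_{r-1}(x)$, the products of transition probabilities telescope. It follows that $u=(u_1,\dots,u_n)$ is uniform on $\Lambda_a$. Likewise, a given $z=(z_1,\dots,z_n)\in\Lambda_{2a}$ has probability

$$P_{\mu(z)}(\theta)/(\kappa N_a),$$

where $\mu(z)$ is the number of zero coordinates of $z$.

Suppose $u_{k-1}=i$ and $z_{k-1}\le2i$. For $0\le j\le i$, Step 1 shows that the conditional probabilities satisfy

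$$\Pr(z_k\le2j)\ge\frac{P_r(2j+\theta)}{P_r(2i+\theta)}\ge\frac{P_r(j)}{P_r(i)}=\Pr(u_k\le j).$$

So the chains can be coupled, one step at a time, with $z\le2u$. As $A$ is a down-set,

$$\Pr(\lceil z/2\rceil\notin A)\le\Pr(u\notin A)=c(U)/N_a.$$

*Step 3: counting.*

For $y\in\Lambda_{2a+t}$, define $z\in\Lambda_{2a}$ by $z_k=\max(y_k-t,0)$. Each $z$ arises from exactly $P_{\mu(z)}(t)$ elements $y$. We have

$$y=\lceil z/2\rceil+\lfloor z/2\rfloor+(y-z),\qquad y-z\in\Lambda_t.$$

Thus the monomial $y$ lies in $U^2S_t$ whenever $\lceil z/2\rceil\in A$. Using $t\le\theta$ and Step 2,

$$c(U^2S_t)\le\sum_{\lceil z/2\rceil\notin A}P_{\mu(z)}(t)\le\kappa N_a\Pr(\lceil z/2\rceil\notin A)\le\kappa\,c(U).\qquad∎$$

## 4. Theorem D: the bound (2) and cases (i) and (ii)

**Lemma 4.1.** *Let $Z$ be an irreducible component of $\Sigma_\rho(X,Y)$ and let $\phi\in Z$ be general. Let $U\subset X$ and $W\subset Y$ be the left and right kernels of $\phi|_{X\times Y}$. Then*

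$$c(U)\le c(X)+\rho,\qquad c(W)\le c(Y)+\rho,\qquad\dim Z\le c(UW).$$

*Proof.* Let $\rho'\le\rho$ be the rank of $\phi|_{X\times Y}$. The first two inequalities are clear, and $Z\subset\Sigma_{\rho'}(X,Y)$. At a bilinear form of rank exactly $\rho'$, the tangent space to the variety of forms of rank at most $\rho'$ consists of the forms that vanish on the product of the two kernels [ACGH, Ch. II, §2]. So every element of $T_\phi Z$ annihilates $UW$. ∎

Apply the lemma with $X=S_a$ and $Y=S_e$, where $t=e-a\ge1$. We have $US_t\subset W$, because $\phi(S_a\cdot US_t)=\phi(US_e)=0$. By Lemma 3.2,

$$\dim Z\le c(U^2S_t)\le\rho\max\{2^n,\ N_d/N_a\}.$$

This proves (2), and it proves (3) in case (i).

To justify the sufficient condition stated in (i), let $\nu=\frac{n+1}2\le t$. In the product

$$N_d/N_a=\prod_{k=1}^n\frac{2a+t+k}{a+k},$$

the factors with indices $\nu+j$ and $\nu-j$ multiply to

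$$\frac{(2a+t+\nu)^2-j^2}{(a+\nu)^2-j^2}\ge4.$$

Hence $N_d\ge2^nN_a$.

Now assume (ii). Since $c(U)=c(W)$,

$$2\gamma(W)=\frac{2N_a}{N_e}\gamma(U)\le\frac{2(a+1)}{a+n+1}\gamma(U)\le\frac{n+1}{a+n+1}\gamma(U).$$

Lemma 3.1(2) gives $\dim Z\le N_d\,\gamma(U)\le\rho N_d/N_a$. This proves (3) in case (ii).

## 5. Theorem D: case (iii)

Lemmas 4.1 and 3.1(1) give (3) up to a factor of $2$. By slicing with general hyperplanes, we first reduce this factor to $1+2^{-t}$. We then remove the remaining error using Lemma 3.1(2).

### 5.1. Slicing

Let $n\ge2$ and $d=a+e$. Fix subspaces $X\subset S_a$ and $Y\subset S_e$, and an irreducible closed subvariety $Z\subset S_d^*$. For a nonzero linear form $\ell$, define

$$\pi_k:S_d^*\to S_k^*,\qquad(\pi_k\phi)(g)=\phi(\ell^{d-k}g),$$

$$X_i=\{g\in S_i:\ell^{a-i}g\in X\},\qquad Y_j=\{g\in S_j:\ell^{e-j}g\in Y\}.$$

Indices may equal $-1$, with $S_{-1}=0$. For $\phi\in Z$, let $r(i,j)$ be the rank of $\pi_{i+j}\phi$ on $X_i\times Y_j$. This is also the rank of $\phi$ on $\ell^{a-i}X_i\times\ell^{e-j}Y_j$.

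Fix a general pair $(\phi,\ell)\in Z\times S_1$. Then $\phi$ is a smooth point of $Z$, and the dimensions of the $X_i$ and $Y_j$ are minimal. Subject to these conditions, the ranks $r(i,j)$ and the ranks of the maps $\pi_k|_{T_\phi Z}$ are maximal. Put

$$R(i,j)=r(i,j)+c(X_i)+c(Y_j),$$

$$\iota(i,j)=R(i,j)-R(i-1,j)-R(i,j-1)+R(i-1,j-1).$$

The function $R$ is nondecreasing in each argument. The codimension terms cancel in $\iota$, so

$$\sum_{i=0}^a\sum_{j=0}^e\iota(i,j)=r(a,e).\tag{6}$$

Let $\bar S=S/(\ell)$ and $\bar N_k=\dim\bar S_k=N_k-N_{k-1}$. For subspaces of $\bar S$, the symbols $c$, $\gamma$ and $\Sigma$ refer to the ring $\bar S$. Finally put

$$Z_k=\overline{\pi_k(Z)},\qquad\sigma_k=\frac{\dim Z_k}{N_k},\qquad\tau_k=\frac{\dim Z_k-\dim Z_{k-1}}{\bar N_k},$$

with the convention $\sigma_{-1}=1$. For $k\geq0$, the number $\sigma_k$ is the average of $\tau_0,\dots,\tau_k$ with weights $\bar N_0,\dots,\bar N_k$. Every element of $Z_{i+j}$ has rank at most $r(i,j)$ on $X_i\times Y_j$. Hence

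$$Z_{i+j}\subset\Sigma_{R(i,j)}(S_i,S_j).\tag{7}$$

**Lemma 5.1.** *We have $\tau_0\ge\tau_1\ge\dots\ge\tau_d$. Consequently $\sigma_k$ is nonincreasing in $k$, and $\sigma_{k-1}\ge\tau_k$.*

*Proof.* Let $T\subset S_d$ be the annihilator of $T_\phi Z$. By generic smoothness, $\dim Z_k$ is the rank of $\pi_k|_{T_\phi Z}$, which equals $N_k-\dim(T\cap\ell^{d-k}S_k)$.

Since $\ell$ is general for $T$, we may compute this number in general coordinates with $\ell=x_n$. In the reverse lexicographic order, a form is divisible by $x_n^p$ if and only if its initial monomial is. Therefore $\tau_k=\gamma(J_k)$, where $J_k\subset\bar S_k$ is spanned by the monomials $w$ in $x_0,\dots,x_{n-1}$ with $wx_n^{d-k}\in\operatorname{in}(T)$.

Strong stability of $\operatorname{in}(T)$ gives $J_k\bar S_1\subset J_{k+1}$. Now apply Lemma 3.1(1). ∎

**Lemma 5.2.** *Let $t\ge1$, $n+1\ge3t$, $i\ge t-1$ and $k=2i+t\le d$. Then*

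$$N_i\sigma_k\le N_{i-1}\sigma_{k-2}+\bar N_i\,\frac{\tau_{k-1}+\tau_k}2.$$

*Proof.* Write $\sigma_k=\lambda\sigma_{k-2}+(1-\lambda)\tau$. Here $\lambda=N_{k-2}/N_k$, and $\tau$ is the average of $\tau_{k-1}$ and $\tau_k$ with weights $\bar N_{k-1}\le\bar N_k$. By Lemma 5.1,

$$\tau\le\tfrac12(\tau_{k-1}+\tau_k)\le\sigma_{k-2}.$$

So it suffices to show $\lambda\le N_{i-1}/N_i$, that is,

$$\frac{k(k-1)}{(k+n)(k+n-1)}\le\frac i{i+n}.$$

This rearranges to $t(t-1)\le i(n+1-2t)$, which follows from the hypotheses. ∎

**Lemma 5.3.** *Let $0\le i\le a$, $0\le j\le e$ and $k=i+j$. Then $\iota(i,j)\ge0$. Moreover there are subspaces $X'\subset\bar S_i$ and $Y'\subset\bar S_j$ such that*

$$c(X')=R(i,j-1)-R(i-1,j-1),\qquad c(Y')=R(i-1,j)-R(i-1,j-1),$$

$$\bar N_k\tau_k\le\dim\Sigma_{\iota(i,j)}(X',Y').$$

*Proof.* Consider the bilinear form $\phi_k=\pi_k\phi$ on $X_i\times Y_j$. Let $\tilde X\subset X_i$ be the orthogonal of $\ell Y_{j-1}$, and let $\tilde Y\subset Y_j$ be the orthogonal of $\ell X_{i-1}$. Let $X'$ and $Y'$ be their images in $\bar S$.

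We have $\dim\tilde X=\dim X_i-r(i,j-1)$. The kernel of $\tilde X\to X'$ is $\tilde X\cap\ell X_{i-1}$, which has dimension $\dim X_{i-1}-r(i-1,j-1)$. This gives the formula for $c(X')$. The formula for $c(Y')$ follows by symmetry.

Next we compute the rank of $\phi_k$ on $\tilde X\times\tilde Y$. Divide $X_i$ and $Y_j$ by the kernels of $\phi_k$, so that the pairing becomes perfect of rank $r(i,j)$. The image of $\tilde X$ then has dimension $r(i,j)-r(i,j-1)$. Its subspace orthogonal to $\tilde Y$ is its intersection with the image of $\ell X_{i-1}$, which has dimension $r(i-1,j)-r(i-1,j-1)$. So the rank is $\iota(i,j)$. In particular $\iota(i,j)\ge0$.

Identify $\bar S_k^*$ with the functionals on $S_k$ that vanish on $\ell S_{k-1}$, and let

$$G=\{\psi\in\bar S_k^*:\ \phi_k+\psi\in Z_k\}.$$

This is a nonempty fibre of the dominant map $Z_k\to Z_{k-1}$, so $\dim G\ge\bar N_k\tau_k$.

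Let $\psi\in G$. The form $\phi_k+\psi$ agrees with $\phi_k$ on $\ell X_{i-1}\times Y_j$ and on $X_i\times\ell Y_{j-1}$. In particular it determines the same spaces $\tilde X$ and $\tilde Y$. Its rank on $X_i\times Y_j$ is at most $r(i,j)$. By the computation above, its rank on $\tilde X\times\tilde Y$ is at most $\iota=\iota(i,j)$.

Thus the minors of size $\iota+1$ of $(\phi_k+\psi)|_{\tilde X\times\tilde Y}$ vanish on $G$. As polynomials in $\psi$, their homogeneous parts of degree $\iota+1$ are the minors of $\psi|_{\tilde X\times\tilde Y}$. The top-degree forms of the ideal of $G$ define a cone of dimension $\dim G$, and we have shown that this cone lies in $\Sigma_\iota(X',Y')$. ∎

### 5.2. An exponentially small error

**Proposition 5.4.** *Let $t\ge0$, $n+1\ge3t$, $e\ge a+t$ and $d=a+e$. For all subspaces $X\subset S_a$ and $Y\subset S_e$,*

$$\dim\Sigma_\rho(X,Y)\le\frac{N_d}{N_a}\Big(c(X)+c(Y)+(1+2^{-t})\rho\Big).$$

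*Proof.* We use induction on $t$, for all $n$ simultaneously. The case $t=0$ follows from Lemmas 4.1 and 3.1(1), since $N_e\ge N_a$.

Let $t\ge1$, and apply §5.1 to a component $Z$ of $\Sigma_\rho(X,Y)$. Let $0\le i\le a$ and $j\in\{i+t-1,\ i+t\}$. The induction hypothesis applies in $\bar S$ with parameter $t-1$. Together with Lemma 5.3, it gives

$$\begin{aligned}\bar N_i\tau_{i+j}&\le c(X')+c(Y')+(1+2^{1-t})\,\iota(i,j)\\&=R(i,j)-R(i-1,j-1)+2^{1-t}\iota(i,j).\end{aligned}\tag{8}$$

Put $i_0=\min(a,t-2)$. We claim that

$$N_{i_0}\sigma_{2i_0+t}\le R(i_0,i_0+t-1).\tag{9}$$

If $t=1$, then $i_0=-1$ and both sides are zero. If $t\ge2$, the pair $(i_0,\,2i_0+t-1)$ is good by (ii). Then (7) and §4 give $N_{i_0}\sigma_{2i_0+t-1}\le R(i_0,i_0+t-1)$, and (9) follows from Lemma 5.1.

Apply Lemma 5.2 for $i=i_0+1,\dots,a$, and insert (8) and (9). The differences of $R$ telescope along the two diagonals $j=i+t-1$ and $j=i+t$. The terms $\iota(i,j)$ that occur sum to at most $\rho$, by (6). We obtain

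$$\begin{aligned}N_a\sigma_{2a+t}\le{}&R(i_0,i_0+t-1)+\tfrac12\big[R(a,a+t-1)-R(i_0,i_0+t-1)\big]\\&+\tfrac12\big[R(a,a+t)-R(i_0,i_0+t)\big]+2^{-t}\rho.\end{aligned}$$

Since $R$ is nondecreasing, the right side is at most $R(a,e)+2^{-t}\rho$. Finally, $\sigma_d\le\sigma_{2a+t}$ and $R(a,e)\le\rho+c(X)+c(Y)$. ∎

### 5.3. Removing the error

**Proposition 5.5.** *Let $t$ be an integer with $n+1\ge3t$ and $2^t\ge12(1+a/n)^2$. Then (3) holds for all $e\ge a+t$.*

*Proof.* Note that $t\ge4$. Apply §5.1 with $X=S_a$ and $Y=S_e$ to a component $Z$ of $\Sigma_\rho(S_a,S_e)$. In this case $R=r$. We prove by induction on $i\le a$ that

$$N_i\sigma_{2i+t}\le R(i,i+t).\tag{10}$$

The case $i=a$ gives $N_a\sigma_d\le\rho$, which is (3).

For $0\le i\le t-2$, inequality (10) follows from (7) and case (ii). So let $i\ge t-1$, and put

$$j=i+t,\qquad k=i+j,\qquad\epsilon=\frac{\bar N_i}{N_i}=\frac n{n+i},$$

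$$p=R(i,j-1)-R(i-1,j-1),\qquad q=R(i,j-1)-R(i,j-2).$$

Apply Lemma 5.3 at $(i,j-1)$. The resulting spaces satisfy $c(X')+\iota(i,j-1)=p$ and $c(Y')+\iota(i,j-1)=q$. By Lemma 4.1, there are subspaces $U\subset\bar S_i$ and $W\subset\bar S_{j-1}$ with

$$c(U)\le p,\qquad c(W)\le q,\qquad\tau_{k-1}\le\gamma(UW).$$

The number $p$ is the increase in rank caused by adding $\bar N_i$ rows to a matrix, so $p\le\bar N_i$. After shrinking $U$, we may assume that $c(U)=p$. Then $\gamma(U)=p/\bar N_i$ and $\gamma(W)\le q/\bar N_i$.

By Lemmas 5.1 and 5.2,

$$\sigma_k\le(1-\epsilon)\sigma_{k-2}+\epsilon\tau_{k-1}.\tag{11}$$

*Case 1: $2q\le\epsilon p$.* Lemma 3.1(2), applied in the ring $\bar S$ of $n$ variables, gives $\bar N_i\tau_{k-1}\le p$. By (11) and the induction hypothesis,

$$N_i\sigma_k\le R(i-1,j-1)+p=R(i,j-1)\le R(i,j).$$

*Case 2: $2q>\epsilon p$.* Lemma 3.1(1) gives $\bar N_i\tau_{k-1}\le p+q\le3q/\epsilon$. With $\omega=\epsilon^2/3$, this reads

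$$\omega N_i\tau_{k-1}\le q.$$

Our hypothesis on $t$ implies $2^{2-t}\le\omega$. So (7) and Proposition 5.4, with parameter $t-2$, give

$$N_i\sigma_{k-2}\le(1+\omega)R(i,j-2).$$

Since $\omega\le\epsilon$ and $\tau_{k-1}\le\sigma_{k-2}$, inequality (11) remains true with $\omega$ in place of $\epsilon$. Therefore

$$N_i\sigma_k\le(1-\omega^2)R(i,j-2)+q\le R(i,j-1)\le R(i,j).$$

This proves (10) in both cases. ∎

**End of the proof of Theorem D.** Put $t=d-2a\ge1$. Suppose that (iii) holds and that (i) and (ii) fail. Then $2t\le n\le2a$, so

$$2^a\ge2^t\ge(a+1)^3.$$

As $a\ge1$, this forces $a\ge11$. Hence $t\ge11$ and $n\ge22$.

Put $t'=\lfloor2t/3\rfloor$. Then $3t'\le n$, and

$$2^{t'}\ge\frac{(a+1)^2}2\ge12\Big(\frac{3a}{22}\Big)^2\ge12\Big(\frac{n+a}n\Big)^2.$$

So Proposition 5.5 applies with $t'$ in place of $t$. ∎

## 6. Maximal rank and Fröberg's conjecture

**Proposition 6.1.** *In (1), assume that all $a_i\ge0$, and put*

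$$a=\max a_i,\qquad P=\sum_iN_{a_i},\qquad Q=\sum_jN_{d_j}.$$

*The general map has maximal rank on global sections in each of the following cases:*

1. *the pair $(a,\min d_j)$ is good;*
2. *all the $d_j$ equal one integer $d>2a$, and $P\ge2^nbN_a$.*

*Proof.* Let $H$ be the vector space of all maps (1). Let $h$ be the dimension of the cokernel on global sections of a general $M\in H$. We must show that $h\le\max(0,Q-P)$.

Consider the incidence variety

$$\mathcal I=\Big\{(M,\Phi)\in H\times\bigoplus_jS_{d_j}^*:\ \Phi\circ M=0\Big\}.$$

Projecting to $H$ shows that $\dim\mathcal I\ge\dim H+h$.

For $\Phi=(\phi_1,\dots,\phi_b)$ and $0\le k\le a$, put

$$U_k=\{g\in S_k:\ \phi_j(gS_{d_j-k})=0\text{ for all }j\}.$$

The $i$-th column $(f_{ji})_j$ of $M$ is constrained by the equations

$$\sum_j\phi_j(f_{ji}g)=0\qquad(g\in S_{a_i}).$$

These impose exactly $c(U_{a_i})$ independent linear conditions on that column.

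Stratify the tuples $\Phi$ by the number $\theta=\gamma(U_a)\in[0,1]$. Since $U_kS_{a-k}\subset U_a$, Lemma 3.1(1) gives $c(U_{a_i})\ge\theta N_{a_i}$. So the fibre of $\mathcal I$ over $\Phi$ has dimension at most $\dim H-\theta P$.

On the stratum $\theta$, each $\phi_j$ lies in $\Sigma_{\theta N_a}(S_a,S_{d_j-a})$. In case 1, every pair $(a,d_j)$ is good, so by (3) the stratum has dimension at most $\theta Q$. In case 2, inequality (2) bounds its dimension by $\theta\max(2^nbN_a,Q)$. In both cases the dimension is at most $\theta\max(P,Q)$. Hence

$$h\le\max_{0\le\theta\le1}\theta\big(\max(P,Q)-P\big)=\max(0,Q-P).\qquad∎$$

We also use the inequality

$$\frac{N_{2e-1}}{N_{e-1}}=\prod_{k=1}^n\frac{2e-1+k}{e-1+k}\le2^n.\tag{12}$$

**Proof of Theorem B.** Part 1 is case 1 of Proposition 6.1.

For part 2, case 2 of the proposition shows that $S_a^s\to S_{a+e}^b$ has maximal rank for $0\le a\le e-1$. By (12), this map is surjective for $a=e-1$, and hence for all larger $a$. For $a<0$ its source is zero. ∎

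**Proof of Theorem A.** For $d<2e$, the coefficient of $z^d$ in the untruncated Fröberg series is

$$N_d-\sum_{e_i\le d}N_{d-e_i}.$$

Once $S/I$ vanishes in one degree, it vanishes in all higher degrees. So the conjecture holds up to a degree $D<2e$ provided that the map

$$\bigoplus_{e_i\le d}S_{d-e_i}\longrightarrow S_d\tag{13}$$

has maximal rank for $e\le d\le D$. For this map, $a=d-e$ and $d-2a=2e-d$.

In the range of part 2, either $d-2a\ge\frac{n+1}2$, or $d-2a\ge3\log_2e\ge3\log_2(a+1)$. In the range of part 3, we have $n\ge2e-1\ge2a+1$. In each case $(a,d)$ is good, and Proposition 6.1 applies.

Under the hypothesis of part 1, the source of (13) has dimension at least $2^nN_{d-e}$. By case 2 of Proposition 6.1, the map (13) has maximal rank for all $e\le d\le2e-1$. By (12), it is surjective for $d=2e-1$. Thus the Hilbert series of $S/I$ and the conjectured series agree up to degree $2e-1$, and both vanish from that degree on. ∎
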